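\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\defin}{\textbf}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ind}{\operatorname{ind}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\aA}{{\mathcal A}}
\newcommand{\jJ}{{\mathcal J}}
\newcommand{\oO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\uU}{{\mathcal U}}
\newcommand{\wW}{{\mathcal W}}
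\newcommand{\bD}{\mathbf{D}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar{\partial}}
\numberwithin{equation}{section}

\title[Super-rigidity in dimension four]{Super-rigidity for closed pseudoholomorphic curves in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32Q65; Secondary 57K43, 53D45}

\begin{document}

\begin{abstract}
We settle the remaining case of the super-rigidity conjecture, which concerns curves of genus at least two in symplectic $4$-manifolds. The conjecture is false in general. It holds on a closed symplectic $4$-manifold if and only if there is no nodal symplectic surface of index zero and genus at least two; on the $k$-fold blowup of $\CC P^2$, for instance, it holds exactly when $k\le 9$. We prove on the other hand that in every closed symplectic $4$-manifold, all simple index zero curves up to any given area can be made super-rigid by a perturbation of the almost complex structure that is small in $W^{1,p}$. The perturbation cannot in general be small in~$C^1$. The proof rests on deforming invertible Cauchy-Riemann operators to antilinear perturbations of theta characteristics.
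\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

A count of $J$-holomorphic curves is easiest to interpret when the multiple covers of each rigid simple curve stay away from all other curves. The linearized form of this requirement is called \emph{super-rigidity}. Bryan and Pandharipande \cite{BP} proposed that it should hold generically in Calabi-Yau $3$-folds, and Gerig and Wendl stated the following general version in \cite[Conjecture~1.1]{GW}.

\begin{conj}
\label{conj}
Let $(M,\omega)$ be a closed symplectic manifold of dimension at least four. For a Baire set of $\omega$-tame almost complex structures~$J$, all simple closed $J$-holomorphic curves of index~$0$ are super-rigid.
\end{conj}

The main theorem of \cite{GW}, which builds on work of Taubes \cite{Taubes:counting,Taubes:SW}, proves the part of this statement that concerns unbranched covers. After a partial result of Eftekhary \cite{Eftekhary}, Wendl \cite[Theorem~A]{Wendl:super} proved the conjecture in all dimensions greater than four, and in dimension four for curves of genus $0$ or~$1$; see also \cite{DW:BN}. This leaves the curves of genus $g\ge2$ in dimension four. Here Lee and Parker \cite[Proposition~8.6]{LP} found super-rigid examples, by perturbing canonical curves in K\"ahler surfaces.

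We will show that the remaining case of Conjecture~\ref{conj} is false as soon as it is not vacuous. We will also show that its conclusion can nonetheless be achieved, on every closed symplectic $4$-manifold and up to any given area, by perturbations that are bounded rather than small in~$C^1$. The reason is that every regular index~$0$ curve of positive genus can be turned into a curve of Lee-Parker type without creating new curves of the same area.

\subsection{The main results}
\label{sec:main}

From now on $(M,\omega)$ is a closed connected symplectic $4$-manifold, and $\jJ$ denotes either the space of smooth $\omega$-tame almost complex structures or the space of $\omega$-compatible ones. All results hold for both choices. A \defin{curve} is a nonconstant $J$-holomorphic map $u:(\Sigma,j)\to(M,J)$ from a closed connected Riemann surface, considered up to parametrization. Its \defin{area} is $\int_\Sigma u^*\omega$, and if $\Sigma$ has genus~$g$, its \defin{index} is
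$$
\ind(u)=2g-2+2c_1(u).
$$
Every curve has the form $v\circ\varphi$ with $v$ simple and $\varphi$ a holomorphic map of some degree $d\ge1$. If $\varphi$ has $Z(d\varphi)\ge0$ branch points, counted with multiplicity, then
\begin{equation}
\label{eqn:cover}
\ind(v\circ\varphi)=d\cdot\ind(v)+Z(d\varphi).
\end{equation}

For any symmetric connection $\nabla$ on $M$, the linearized operator at $u$ is
\begin{equation}
\label{eqn:Du}
\bD_u\eta=\tfrac12\big(\nabla\eta+J\circ\nabla\eta\circ j+(\nabla_\eta J)\circ Tu\circ j\big).
\end{equation}
If $u$ is immersed, this induces the \defin{normal operator} $\bD_u^N$, a real-linear Cauchy-Riemann type operator on the complex line bundle $N_u=u^*TM/\im du$. The curve is \defin{Fredholm regular} when $\bD_u^N$ is surjective, and it has index~$0$ when $\deg N_u=g-1$.

A Cauchy-Riemann type operator $\bD$ on $N\to\Sigma$ pulls back under any holomorphic branched cover $\varphi:\widetilde\Sigma\to\Sigma$ to an operator $\varphi^*\bD$ on $\varphi^*N$, characterized by $(\varphi^*\bD)(w\circ\varphi)=\varphi^*(\bD w)$. We call $\bD$ \defin{super-rigid} if $\varphi^*\bD$ is injective for all such~$\varphi$. A simple curve $u$ is \defin{super-rigid} if it is immersed, has index~$0$, and $\bD_u^N$ is super-rigid.

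Our first result extends the theorem of \cite{GW} in dimension four from unbranched covers to all covers, at the cost of an area bound and a different notion of genericity.

\begin{thm}
\label{thm:dense}
For every $E>0$ there is a subset $\sS_E\subset\jJ$, open in the $C^1$-topology and dense in the $W^{1,p}$-topology for every $p<\infty$, such that for all $J\in\sS_E$, every simple $J$-holomorphic curve of index~$0$ and area at most~$E$ is super-rigid.
\end{thm}

In particular, $\sS_E$ is dense in $C^{0,\alpha}$ for every $\alpha<1$. The next theorem shows that it cannot in general be dense in~$C^1$. By a \defin{nodal symplectic surface} we mean a closed connected immersed symplectic surface whose only self-intersections are positive transverse double points. Its genus is that of the domain.

\begin{thm}
\label{thm:false}
The following conditions on $(M,\omega)$ are equivalent.
\begin{enumerate}
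\item[(i)] For a Baire set of $J\in\jJ$, all simple index~$0$ curves are super-rigid.
\item[(ii)] For a $C^1$-dense set of $J\in\jJ$, all simple index~$0$ curves are super-rigid.
\item[(iii)] There is no nodal symplectic surface $C$ of genus $g\ge2$ with $c_1(C)=1-g$.
\end{enumerate}
If such a surface $C$ exists, then there is a nonempty $C^1$-open set of $J\in\jJ$, each admitting a simple, immersed and Fredholm regular index~$0$ curve $u$ homologous to~$C$ and a degree two map $\varphi$ such that $\varphi^*\bD_u^N$ is not injective. On a nonempty $C^\infty$-open subset, some branched double cover of $u$ is moreover the limit of a sequence of simple $J$-holomorphic curves.
\end{thm}

The last statement means that super-rigidity fails geometrically as well as infinitesimally.

\begin{example}
Blow up $\CC P^2$ at $14$ points of a smooth quartic. The proper transform has genus~$3$ and $c_1=-2$, so Conjecture~\ref{conj} is false for this K\"ahler surface.
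\end{example}

\begin{remark}
\label{remark:allAreas}
When (iii) fails, we do not know whether there is always a single smooth $J$ that works for all areas at once. The proof of Theorem~\ref{thm:dense} is an induction on the area, and its successive perturbations need not be small in~$C^1$.
\end{remark}

\subsection{Application to specific $4$-manifolds}
\label{sec:which}

For many manifolds, condition (iii) reduces to the pair of inequalities
\begin{equation}
\label{eqn:nef}
c_1^2\ge0\qquad\text{and}\qquad c_1\cdot[\omega]\ge0.
\end{equation}

\begin{thm}
\label{thm:which}
If \eqref{eqn:nef} holds, then Conjecture~\ref{conj} is true for $(M,\omega)$. The converse holds whenever some finite cover $M'$ of $M$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $M'$ is a (possibly trivial) blowup of a rational or ruled surface;
\item[(b)] $b^+(M')>1$, and the minimal model of $M'$ has $c_1^2>0$;
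\item[(c)] $b^+(M')=1$, $b_1(M')=0$, and the minimal model of $M'$ has $b_2\ge3$.
\end{enumerate}
\end{thm}

Thus the conjecture holds on the $k$-fold blowup of $\CC P^2$ exactly when $k\le9$, and it fails on every ruled surface over a base of genus at least two. We have not been able to decide whether \eqref{eqn:nef} is necessary in all cases, e.g.~for manifolds of Kodaira dimension one with $b^+>1$.

Here and later, $\jJ_*\subset\jJ$ denotes a Baire subset for which all simple curves are Fredholm regular, and all simple index~$0$ curves are immersed with only transverse double points; see \cite{MS} and \cite[\S4.6]{Wendl:lectures}. By \eqref{eqn:cover}, all curves have nonnegative index when $J\in\jJ_*$.

Write $K=-c_1$, identify $H_2$ with $H^2$, and call a class \defin{effective} if it is a nonnegative integer combination of $J$-holomorphic curves. Let $K_0$ be the pullback of the canonical class of a minimal model, and $E_1,\dots,E_k$ the classes of the blowups. We use three facts from Seiberg-Witten theory, in which $J$ is any compatible structure.
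\begin{enumerate}
\item[(F1)] If $b^+>1$, then $K$ and $K_0$ are effective (\cite{Taubes:SW} and the blowup formula).
\item[(F2)] Suppose $b^+=1$ and $A^2\ge K\cdot A$. If $b_1=0$, or if the manifold is a blowup of a ruled surface with fiber $F$ and $A\cdot F\ne-1$, then $A$ or $K-A$ is effective (\cite{Taubes:SW} and the wall crossing formula \cite{LL}).
\item[(F3)] Outside of case (a), $K_0^2\ge0$ and $K_0\cdot[\omega]\ge0$, and the $E_i$ are the only classes of exceptional spheres \cite{Taubes:SW,Liu,McDuff}.
\end{enumerate}
When $b^+=1$, the \defin{forward cone} is $\{x\mid x^2\ge0,\ x\cdot[\omega]\ge0\}$. The product of two nonzero classes in it is nonnegative, and vanishes only if they are proportional.

\begin{lemma}
\label{lemma:class}
Lift a compatible $J\in\jJ_*$ to a finite cover~$M'$. Suppose $A\in H_2(M')$ is effective, satisfies $A^2=K\cdot A>0$, and is nonnegative on all exceptional spheres. Then \textup{(iii)} fails for~$M$.
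\end{lemma}
\begin{proof}
A simple curve $C$ in $M'$ projects to a curve of the same index in~$M$, so the adjunction inequality gives $C^2-K\cdot C\ge\ind(C)\ge0$. If $C^2<0$, adjunction then forces $C$ to be an exceptional sphere. Write $A=\sum m_iC_i$ with distinct simple curves $C_i$ and $m_i\ge1$. We have
$$
A\cdot C_i-K\cdot C_i\ge\ind(C_i)\ge0,
$$
by hypothesis if $C_i$ is exceptional, and otherwise because $A\cdot C_i\ge C_i^2$. The sum of the left hand sides with weights $m_i$ is zero, so every $C_i$ has index~$0$. Some $C_i$ has $K\cdot C_i>0$. By \eqref{eqn:cover}, its projection covers a simple index~$0$ curve with $c_1<0$, and this is a nodal symplectic surface violating~(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:which}]
By Theorem~\ref{thm:false}, it suffices to examine~(iii). A surface $C$ violating it, with $\delta$ double points, has $C^2=g-1+2\delta>0$ and $c_1(C)<0$. This is incompatible with \eqref{eqn:nef}: if $b^+=1$, both $c_1$ and $C$ would lie in the forward cone, and if $b^+>1$, (F1) would imply $c_1=0$.

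Now suppose \eqref{eqn:nef} fails on $M$, and hence on~$M'$. We exhibit a class $A$ as in Lemma~\ref{lemma:class}. In case~(b), take $A=K_0$.

In case~(a), the line class $H$ or the fiber class $F$ lies in the forward cone and is nonnegative on exceptional spheres. By the beginning of the proof of Lemma~\ref{lemma:class}, it is nonnegative on all effective classes. It is also positive on~$c_1$, so the failure of \eqref{eqn:nef} means that $c_1^2<0$.

If $M'$ is rational, it is therefore a blowup of $\CC P^2$ at ten or more points. Take
$$
A=9H-3(E_1+\dots+E_8)-2E_9-2E_{10},\qquad A^2=K\cdot A=1.
$$
An exceptional class other than the $E_i$ has the form $dH-\sum n_iE_i$ with $n_i\ge0$ and $3d-\sum n_i=1$, so its product with $A$ is at least~$3$. Since $H\cdot(K-A)<0$, (F2) shows that $A$ is effective.

If $M'$ is ruled over a surface of genus $h\ge1$, then either $h\ge2$, or $h=1$ and $M'$ is not minimal. After passing to a double cover of the base in the first case, we can assume that $h$ is odd and $M'$ is a blowup of the trivial bundle. Let $S$ be the section class of square zero, so that $K=-2S+(2h-2)F+\sum E_i$ and the exceptional classes are $E_i$ and $F-E_i$. Take
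$$
A=S+\tfrac{h-1}{2}F\quad\text{if } h\ge3,\qquad A=5S+F-3E_1\quad\text{if } h=1.
$$
The numerical conditions are immediate, and $F\cdot(K-A)<0$, so (F2) applies.

In case~(c), we can assume that $M'$ is not rational. The intersection lattice of the minimal model has signature $(1,n)$ with $n\ge2$. Its isometries preserving the forward cone form a lattice in $\operatorname{O}(1,n)$, so by the Borel density theorem every nonzero class has an infinite orbit. For a class in the forward cone, $[\omega]$ is thus unbounded on the orbit. If $K_0$ is not torsion, choose $c$ in its orbit with large area. Then $c$ is characteristic and not proportional to~$K_0$, and we can take $A=\frac12(K_0+c)$ modulo torsion, since
$$
A^2=K\cdot A=\tfrac12(K_0^2+K_0\cdot c)>0.
$$
If $K_0$ is torsion, then $M'$ is not minimal, and the lattice is even and indefinite. It contains a class $B$ of square~$2$ and large area, and we take $A=B-E_1$. In both cases $K-A$ has negative area, so $A$ is effective.
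\end{proof}

\subsection{Outline of the paper}

In \S\ref{sec:proof} we deduce Theorems~\ref{thm:dense} and~\ref{thm:false} from three technical results. The first is nonlinear and is proved in \S\ref{sec:nonlinear}. The second produces super-rigid operators and occupies \S\ref{sec:hyperbolic} and \S\ref{sec:components}. The third produces kernels on double covers and is proved in \S\ref{sec:double}.

\subsection*{Conventions}

Dimensions and indices are real, except that $h^0$ denotes a complex dimension. We fix $p>2$, write $K_\Sigma$ for the canonical bundle of~$\Sigma$, and abbreviate ``Cauchy-Riemann type operator'' to ``operator''. Operators have smooth coefficients except in \S\ref{sec:components}. For elliptic regularity and the similarity principle we refer to \cite[\S2.3, Appendices B and C]{MS}.

\section{The main argument}
\label{sec:proof}

\subsection{Compactness and continuity}

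We need Gromov compactness in the form proved by Ivashkovich and Shevchishin \cite[Theorem~1.1]{IS}. If $J_k\to J$ in~$C^0$, then any sequence of $J_k$-holomorphic curves of bounded genus and area has a subsequence converging to a stable nodal $J$-holomorphic curve. Away from the nodes, the complex structures on the domains converge in $C^\infty$ and the maps converge in~$W^{1,p}$. The index argument below is that of \cite[\S1.2]{GW}.

\begin{lemma}
\label{lemma:compact}
Suppose $J_k\in\jJ$ is bounded in $C^1$ and converges in $C^0$ to $J\in\jJ$, and that no simple $J$-holomorphic curve of area at most $E$ has negative index. Let $u_k$ be $J_k$-holomorphic curves of area at most $E$ with $\ind(u_k)\le0$. Then a subsequence has index~$0$ and converges in $C^1$ to $v\circ\varphi$, where $v$ is a simple $J$-holomorphic curve of index~$0$ and $\varphi$ is unbranched.
\end{lemma}
\begin{proof}
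Since $\omega$ tames the $J_k$ uniformly, $|c_1(u_k)|$ is bounded, and hence so is the genus. Let $u^1,\dots,u^r$ be the components of a nodal limit, with $n_i$ nodal points on~$u^i$. For large $k$,
$$
\ind(u_k)=\sum_i\big(\ind(u^i)+n_i\big).
$$
A nonconstant component has $\ind(u^i)\ge0$ by \eqref{eqn:cover}, and a constant one has $\ind(u^i)+n_i>0$ by stability. There are thus no nodes, and \eqref{eqn:cover} shows that the limit has the stated form. As $J_k\circ u_k$ is bounded in $W^{1,p}$, elliptic estimates bound $u_k$ in $W^{2,p}$, which gives convergence in~$C^1$.
\end{proof}

Fix a complex line bundle $N$ over a closed oriented surface~$\Sigma$. We topologize the set of pairs $(j,\bD)$, where $\bD$ is an operator on $N\to(\Sigma,j)$, by $C^\infty$-convergence of $j$ and uniform convergence of the coefficients of~$\bD$.

\begin{defn}
An operator is \defin{stably super-rigid} if all operators in some neighborhood of it are super-rigid. It is \defin{stably non-rigid} if every operator in some neighborhood has a non-injective pullback under some branched cover of degree at most two.
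\end{defn}

On a bundle of negative degree every operator is stably super-rigid, since a nontrivial solution has only zeros of positive order. This covers the index~$0$ curves of genus~$0$.

\begin{lemma}
\label{lemma:continuity}
Suppose $J_k\to J$ in $C^1$, $j_k\to j$ in $C^\infty$, and $u_k:(\Sigma,j_k)\to(M,J_k)$ are curves converging in $C^1$ to an immersed curve~$u$. Then $\bD^N_{u_k}\to\bD^N_u$ under suitable complex bundle isomorphisms $N_{u_k}\cong N_u$.
\end{lemma}
\begin{proof}
Let $\Pi_k:u^*TM\to u_k^*TM$ be parallel transport along short geodesics. The complex-linear map $\Phi_k=\frac12(\Pi_k-J_k\Pi_kJ)$ converges to the identity in $C^1$ in local charts. Realize $N_u$ as a complex subbundle of $u^*TM$ and $N_{u_k}$ as $\Phi_k(N_u)$. The projections onto $N_{u_k}$ along $\im du_k$ converge uniformly, and the claim follows from \eqref{eqn:Du}.
\end{proof}

We will also use the implicit function theorem for $C^1$-small changes of~$J$. If $u$ is a Fredholm regular $J$-holomorphic curve of index~$0$ and $J'$ is $C^1$-close to~$J$, then there is exactly one $J'$-holomorphic curve in a fixed small neighborhood of~$u$, and it tends to $u$ in $C^1$ as $J'\to J$.

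\subsection{Three technical results}

The first result changes the normal operator of a curve by a large amount. Its essential part is~(c).

\begin{prop}
\label{prop:nonlinear}
Let $J\in\jJ$, let $u:\Sigma\to M$ be a simple immersed $J$-holomorphic curve, and let $\Sigma_0\subset\Sigma$ be a compact set containing no preimage of a self-intersection. Suppose $\{A_t\}_{t\in[0,1]}$ is a smooth family of real-linear bundle maps $N_u\to\Lambda^{0,1}T^*\Sigma\otimes N_u$ supported in $\Sigma_0$, with $A_0=0$. Then there are $J_k\in\jJ$, defined for large $k$, with the following properties.
\begin{enumerate}
\item[(a)] $J_k=J$ along $u$ and outside the $e^{-k}$-neighborhood of $u(\Sigma_0)$. The sequence is bounded in $C^1$ and converges to $J$ in $W^{1,p}$ for every $p<\infty$.
\item[(b)] The normal operator of $u$ with respect to $J_k$ is $\bD_u^N+A_1$.
\item[(c)] Suppose $\bD_u^N+A_t$ is injective for all~$t$. If $J_k$-holomorphic curves $u_k$ converge to $u$ in $C^1$ along a sequence $k\to\infty$, then $u_k$ is a reparametrization of $u$ for large~$k$.
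\end{enumerate}
\end{prop}

In the other two results, $N$ is a line bundle of degree $g-1$ over a closed Riemann surface $\Sigma$ of genus~$g$, so all operators on $N$ have index~$0$. A complex-linear operator is the same as a holomorphic structure on~$N$. It is a \defin{theta characteristic} if $N^2\cong K_\Sigma$ holomorphically.

\begin{prop}
\label{prop:rigid}
Suppose $g\ge1$, $\bD$ is an invertible operator on $N$, and $Z\subset\Sigma$ is finite. There is a smooth family of zeroth-order terms $\{A_t\}_{t\in[0,1]}$, vanishing on a fixed neighborhood of $Z$, such that $A_0=0$, every $\bD+A_t$ is invertible, and $\bD+A_1$ is stably super-rigid.
\end{prop}

\begin{prop}
\label{prop:nonrigid}
Suppose $g\ge2$.
\begin{enumerate}
\item[(a)] If $\bD_0$ is complex linear and is not a theta characteristic, then $\bD_0+A$ is stably non-rigid for all sufficiently $L^p$-small zeroth-order terms~$A$.
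\item[(b)] There is an invertible $\bD_0$ as in \textup{(a)} with the following property. If a simple immersed $J$-holomorphic curve $u$ has normal operator isomorphic to~$\bD_0$, then for all $J'$ sufficiently $C^\infty$-close to $J$, the nearby $J'$-holomorphic curve has a branched double cover that is a limit of simple $J'$-holomorphic curves.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem~\ref{thm:dense}}

Define $\sS_E$ as the set of $J\in\jJ$ for which every simple curve with area at most $E$ and index at most~$0$ has index~$0$, is immersed, and has a stably super-rigid normal operator. These sets decrease as $E$ grows.

\textsl{Step 1: $\sS_E$ is $C^1$-open.}
Otherwise there are $J_k\to J\in\sS_E$ and simple $J_k$-holomorphic curves $u_k$ violating the definition. By Lemma~\ref{lemma:compact}, we can assume $u_k\to v\circ\varphi$ with $\varphi$ unbranched and $v$ super-rigid. Both $v$ and $v\circ\varphi$ are then Fredholm regular of index~$0$. Let $v_k$ be the $J_k$-holomorphic curve near~$v$. The uniqueness part of the implicit function theorem at $v\circ\varphi$ gives $u_k=v_k\circ\varphi$, so $\varphi$ has degree one. For large $k$, the curve $u_k$ is therefore immersed of index~$0$, and its normal operator is stably super-rigid by Lemma~\ref{lemma:continuity}. This is a contradiction.

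\textsl{Step 2: Every $J\in\sS_E\cap\jJ_*$ is a $W^{1,p}$-limit of elements of $\sS_{2E}$.}
We first observe that there are only finitely many simple index~$0$ curves of area at most~$2E$. An infinite sequence of them would accumulate at some $v\circ\varphi$ as in Lemma~\ref{lemma:compact}. Either $\deg\varphi=1$, or $v$ has area at most $E$ and is super-rigid. In both cases $v\circ\varphi$ is regular, and hence isolated.

Denote these curves by $v_i:\Sigma_i\to M$. Let $Z_i\subset\Sigma_i$ be the finite set of points at which $v_i$ meets itself or one of the others. Call $v_i$ \emph{new} if it has positive genus and area greater than~$E$. The curves that are not new already have stably super-rigid normal operators. For each new curve, apply Proposition~\ref{prop:rigid} to $\bD^N_{v_i}$ and $Z_i$, and use the resulting family in Proposition~\ref{prop:nonlinear}. For large $k$, the perturbation associated to $v_i$ is supported away from a fixed neighborhood of all the other curves, so we can perform all of these perturbations at once. We obtain $J_k\to J$, bounded in $C^1$, for which every $v_i$ is $J_k$-holomorphic with a stably super-rigid normal operator.

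It remains to show that for large $k$, there are no other simple $J_k$-holomorphic curves with index at most~$0$ and area at most~$2E$. A sequence $u_k$ of such curves would subconverge to some $v_i\circ\varphi$ by Lemma~\ref{lemma:compact}. If $v_i$ is not new, then $u_k$ eventually lies in a region where $J_k=J$, so it belongs to our list. If $v_i$ is new, the area bound forces $\deg\varphi=1$, and $u_k=v_i$ by Proposition~\ref{prop:nonlinear}(c). Thus $J_k\in\sS_{2E}$ for large~$k$.

\textsl{Step 3: Induction.}
Any element of $\jJ$ can be approximated by some $J\in\jJ_*$. This $J$ belongs to $\sS_{E_0}$ if $E_0>0$ is smaller than the least area of a $J$-holomorphic curve. Step~2 approximates $J$ in $W^{1,p}$ by an element of $\sS_{2E_0}$, which by Step~1 we can take to lie in~$\jJ_*$. Finitely many repetitions lead to $\sS_{2^mE_0}\subset\sS_E$.
\qed

\subsection{Proof of Theorem~\ref{thm:false}}

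Clearly (i) implies (ii). If (iii) holds and $J\in\jJ_*$, then all simple index~$0$ curves have genus at most one. By \cite[Theorem~A]{Wendl:super}, these are super-rigid for a Baire set of tame or compatible $J$, so (i) holds. We finish by proving the last two assertions, which show in particular that (ii) implies~(iii).

Let $C$ violate (iii). After a symplectic isotopy, its branches are $\omega$-orthogonal at each double point \cite[Lemma~2.3]{Gompf}. After a further $C^1$-small perturbation, they are the coordinate planes in a Darboux chart. Then $C$ is the image of a simple index~$0$ curve $u:\Sigma\to M$ for some compatible $J$ that is integrable near the double points. In particular, $\bD_u^N$ is complex linear near the set $Z$ of their preimages.

Choose $\bD_0$ on $N_u$ as in Proposition~\ref{prop:nonrigid}(b). Holomorphic line bundles are locally trivial, and a $\CC^*$-valued function on a union of small disjoint closed disks extends to~$\Sigma$. After a gauge transformation we can therefore assume $\bD_0=\bD_u^N$ near~$Z$. Proposition~\ref{prop:nonlinear}(b), with $A_t=t(\bD_0-\bD_u^N)$, now gives a compatible $J'$ for which $u$ has normal operator~$\bD_0$.

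For every $J''\in\jJ$ that is $C^1$-close to $J'$, the curve $u$ persists as a simple immersed curve. By Lemma~\ref{lemma:continuity} and Proposition~\ref{prop:nonrigid}(a), its normal operator is invertible but has a non-injective pullback of degree at most two, hence of degree exactly two. The final assertion is Proposition~\ref{prop:nonrigid}(b).
\qed

\section{Normal perturbations with a slow cutoff}
\label{sec:nonlinear}

In this section we prove Proposition~\ref{prop:nonlinear}. We use the normal perturbations of \cite[\S3]{GW}, but we let the parameter $t$ vary slowly with the logarithm of the distance to the curve.

Give $M$ the Hermitian metric obtained by symmetrizing $\omega(\cdot,J\cdot)$, and split $u^*TM=T_u\oplus N_u$ orthogonally, with $T_u=\im du\cong T\Sigma$. The exponential map defines an immersion $\psi$ from a small disk bundle in $N_u$ to~$M$. We choose the radius so small that the image of any point lying over $\Sigma_0$ has no other preimage.

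In local bundle coordinates $(z,w)$, write
\begin{equation}
\label{eqn:block}
\psi^*J=\begin{pmatrix}P&Q\\R&S\end{pmatrix},\qquad (P,Q,R,S)|_{w=0}=(j,0,0,i).
\end{equation}
Formula \eqref{eqn:Du}, applied with the flat connection of these coordinates, gives
\begin{equation}
\label{eqn:normal}
\bD_u^N\sigma=\tfrac12\big(d\sigma+i\,d\sigma\circ j+(\p_wR(z,0)\sigma)\circ j\big).
\end{equation}
The graph of a section $\sigma$ is a complex curve if and only if $R+S\,d\sigma=d\sigma\,(P+Q\,d\sigma)$ along it. For $|d\sigma|\le1$, composing this with $j$ yields
\begin{equation}
\label{eqn:graph}
d\sigma+i\,d\sigma\circ j+R(z,\sigma)\circ j=O(|\sigma|\,|d\sigma|).
\end{equation}

For $w\in(N_u)_z$, define the antilinear map
$$
y_t(z,w)=-2(A_tw)\circ j:(T_u)_z\to(N_u)_z.
$$
Adding its transpose gives a symmetric antilinear endomorphism of $T_{u(z)}M$. Let $Y_t(z,w)$ be its unitary parallel transport to $\psi(z,w)$ along the radial geodesic. Fix a smooth function $\chi:\RR\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and put $t_k(r)=\chi(-k^{-1}\log r)$ and $t_k(0)=1$. Then
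\begin{equation}
\label{eqn:slow}
|t_k(r)-t_k(r')|\le Ck^{-1}\,|\log(r/r')|\qquad\text{for } r,r'>0.
\end{equation}
The field $Y^k(z,w)=Y_{t_k(|w|)}(z,w)$ is smooth and vanishes unless $z\in\Sigma_0$ and $|w|\le e^{-k}$, so it extends by zero to~$M$. Define
$$
J_k=\exp(\tfrac12JY^k)\,J\,\exp(-\tfrac12JY^k)=J+Y^k+O(|w|^2).
$$
This is tame for large~$k$. If $J$ is compatible, then so is $J_k$, because a symmetric antilinear endomorphism belongs to the symplectic Lie algebra.

We have $|Y^k|\le C|w|$, and \eqref{eqn:slow} gives $|\nabla Y^k|\le C$. Since the volume of the support tends to zero, (a) follows. The lower left block of $\psi^*J_k$ is
\begin{equation}
\label{eqn:Rk}
R(z,w)+y_{t_k(|w|)}(z,w)+O(|w|^2),
\end{equation}
uniformly in $k$. Since $t_k=1$ near $0$, \eqref{eqn:normal} proves~(b).

In the situation of (c), $u_k$ can be reparametrized as the image under $\psi$ of the graph of a section $\sigma_k$, with $\sigma_k\to0$ in~$C^1$. Equation \eqref{eqn:graph} holds for $J_k$ with a uniform constant. Together with \eqref{eqn:normal} and \eqref{eqn:Rk}, it gives
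$$
\big|\bD_u^N\sigma_k+A_{t_k(|\sigma_k|)}\sigma_k\big|\le C\|\sigma_k\|_{C^1}\,|\sigma_k|.
$$
Suppose $m_k=\|\sigma_k\|_{C^0}$ is nonzero along a subsequence, and set $\eta_k=\sigma_k/m_k$. Then
$$
\bD_u^N\eta_k+A_{t_k(m_k|\eta_k|)}\eta_k\to0\quad\text{uniformly},
$$
so $\eta_k$ is bounded in $W^{1,p}$. We can assume that $\eta_k$ converges uniformly and weakly in $W^{1,p}$ to some $\eta\ne0$, and that $t_k(m_k)\to t_*\in[0,1]$. At every point where $\eta\ne0$, \eqref{eqn:slow} shows that $t_k(m_k|\eta_k|)\to t_*$. Hence $A_{t_k(m_k|\eta_k|)}\eta_k\to A_{t_*}\eta$ boundedly and at every point, including the zeros of~$\eta$. It follows that $(\bD_u^N+A_{t_*})\eta=0$, contrary to the hypothesis. Thus $\sigma_k=0$ for large~$k$.
\qed

\section{An open condition implying super-rigidity}
\label{sec:hyperbolic}

The Stokes argument in this section is modeled on that of Lee and Parker \cite[\S3 and \S8]{LP}. We add a curvature term, which makes the condition open and lets us leave the operator unchanged near finitely many points.

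Choose a Hermitian metric on $N$, linear in the first argument, a unitary connection~$\nabla$, and a $1$-form $\beta$ on $\Sigma$ with values in the complex bilinear forms on~$N$. To a local section $w$ we associate the real $1$-form
$$
\lambda(w)=\Im\big(\langle\nabla w,w\rangle-\beta(w,w)\big).
$$
The value of $d\lambda(w)$ at $z$ is a quadratic function of the $1$-jet of $w$ at~$z$. Call an operator $\bD$ \defin{hyperbolic} if the data can be chosen so that, for every $z$, this quadratic form is positive definite on the space of $1$-jets satisfying $\bD w(z)=0$.

\begin{lemma}
\label{lemma:hyperbolic}
Hyperbolic operators are stably super-rigid.
\end{lemma}
\begin{proof}
The spaces of $1$-jets in the definition depend continuously on $z$ and on $(j,\bD)$, so hyperbolicity is an open condition. Given $w\in\ker\varphi^*\bD$, define $\lambda(w)$ on $\widetilde\Sigma$ using the pulled back data. This is a smooth $1$-form. Away from the branch points, $d\lambda(w)$ is nonnegative, and it is positive wherever $w\ne0$. Stokes' theorem implies $w=0$.
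\end{proof}

Now let $\db$ be a theta characteristic, and fix a holomorphic isomorphism $\beta:N^2\to K_\Sigma$. In a local holomorphic frame and coordinate $z=x_1+ix_2$, we have $\beta(w,w)=\beta_0w^2\,dz$, while an antilinear zeroth-order term has the form $Bw=b\bar w\,d\bar z$. Call $B$ \defin{positive} if $\beta_0b$ is everywhere real and positive. This condition is independent of the frame and coordinate, so positive terms exist by a partition of unity.

\begin{lemma}
\label{lemma:LP}
Let $B$ be positive, $Z\subset\Sigma$ finite and $C>0$, and let $U_\delta$ denote the $\delta$-neighborhood of~$Z$. For small $\delta>0$, every operator $\db+A$ with $|A|\le C$ on $\Sigma$ and $A=B$ outside $U_\delta$ is hyperbolic.
\end{lemma}
\begin{proof}
Fix an area form $\mu$ on $\Sigma$ and a Hermitian metric $h$ on $N$ with curvature $\kappa\mu$, and use these for all norms. Define $Lf$ by $i\p\db f=(Lf)\mu$. We will form $\lambda$ from the metric $e^fh$, its Chern connection, and the form $T\beta$, for a function $f$ and a constant $T>0$ to be chosen.

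On $1$-jets with $\db w=-Aw$, we have
\begin{align*}
d\Im\langle\nabla w,w\rangle_{e^fh}&=e^f\big(|\nabla^{1,0}w|^2-|Aw|^2+(Lf-\kappa)|w|^2\big)\mu,\\
-d\Im\beta(w,w)&=4\Re\big(\beta_0\,w\cdot(Aw)(\p_{\bar z})\big)\,dx_1\wedge dx_2.
\end{align*}
The second expression is at least $c|w|^2\mu$ outside $U_\delta$, and at least $-C_1|w|^2\mu$ everywhere, with constants $c,C_1>0$ independent of~$\delta$. Set
$$
C_2=C^2+\max|\kappa|,\qquad T=e(C_2+2)/c,\qquad \Lambda=C_2+eTC_1+1.
$$
If $f$ satisfies
\begin{equation}
\label{eqn:f}
|f|\le1,\qquad Lf\ge-1\text{ on }\Sigma,\qquad Lf\ge\Lambda\text{ on }U_\delta,
\end{equation}
then $d\lambda(w)\ge e^f(|\nabla^{1,0}w|^2+|w|^2)\mu$, which proves hyperbolicity.

To find $f$, choose $\chi_\delta:\Sigma\to[0,1]$ equal to $1$ on $U_\delta$ and supported in $U_{2\delta}$, and let $\bar\chi_\delta$ be its mean. Solve $Lf=(\Lambda+1)(\chi_\delta-\bar\chi_\delta)$ with $f$ of mean zero. As $\delta\to0$, the right hand side tends to zero in~$L^p$, so $f\to0$ uniformly. Since also $\bar\chi_\delta\to0$, \eqref{eqn:f} holds for small~$\delta$.
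\end{proof}

\section{Components of the space of invertible operators}
\label{sec:components}

Assume $g\ge1$ and $\deg N=g-1$. Let $\aA$ be the affine Banach space of operators on $N$ with zeroth-order terms of class~$L^p$. Each of them is a Fredholm map of index~$0$ from $W^{1,p}(N)$ to $L^p(\Lambda^{0,1}T^*\Sigma\otimes N)$. The similarity principle applies to its kernel and to the kernel of its formal adjoint.

\begin{thm}
\label{thm:components}
Every connected component of the set of invertible operators in $\aA$ contains an operator $\db+B$, where $\db$ is a theta characteristic and $B$ is positive.
\end{thm}

We use the classical fact that $\Sigma$ has a theta characteristic with $h^0=0$ and another with $h^0=1$; see \cite{Mumford}. Indeed, the functions $\vartheta[m](2z)$ with half-integer characteristics $m$ embed the Jacobian in projective space. Hence one of them is nonzero at the origin, and one of them, necessarily odd, has nonzero differential there. Riemann's singularity theorem then gives the two values of~$h^0$.

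\begin{proof}
The idea is to reach the wall of non-invertible operators and follow it, staying on one side, until we arrive at a theta characteristic. The description of the wall in the first two steps is in the spirit of \cite{Taubes:counting}.

\textsl{Step 1: Transversality.}
Suppose $r\in\{1,2\}$ and $w_1,\dots,w_r\in\ker\bD$ are linearly independent. We claim that the map
\begin{equation}
\label{eqn:Petri}
A\mapsto\big([Aw_1],\dots,[Aw_r]\big)\in(\coker\bD)^r,
\end{equation}
defined on zeroth-order terms, is surjective. The $w_i$ are pointwise independent over $\RR$ on some nonempty open set. Otherwise $r=2$ and $w_2=fw_1$ for a real function $f$ on a disk where $w_1\ne0$. Then $\db f=0$, so $f$ is constant, contradicting unique continuation. If $(\xi_1,\dots,\xi_r)\in(\ker\bD^*)^r$ annihilates the image of \eqref{eqn:Petri}, then each $\xi_i$ vanishes on this open set, and therefore everywhere. This proves the claim.

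It follows that
$$
\wW_r=\{(\bD,w_1,\dots,w_r)\mid \bD\in\aA,\ \text{the $w_i\in\ker\bD$ are $L^2$-orthonormal}\}
$$
is a separable Banach manifold, whose projection to $\aA$ is Fredholm of index $-r(r+1)/2$. The maps $\wW_2\to\aA$ and $\wW_2\to\wW_1$ thus have indices $-3$ and $-2$. Their images are closed, being defined by $\dim\ker\bD\ge2$. By the Sard-Smale theorem, generic points and generic paths avoid these images. In particular, the set $\wW_1^\circ\subset\wW_1$ where $\dim\ker\bD=1$ meets each component of $\wW_1$ in a dense connected subset.

\textsl{Step 2: The local picture.}
Near any $\bD\in\aA$, Lyapunov-Schmidt reduction gives a smooth map $\Phi$ to $\Hom_\RR(\ker\bD,\coker\bD)$, such that an operator is invertible exactly when its image under $\Phi$ is (cf.~\cite[Appendix~A]{GW}). We have $\Phi(\bD)=0$ and $d\Phi(\bD)A=[A\,\cdot\,]$. If $\dim\ker\bD$ is $1$ or $2$, then $\Phi$ is a submersion at $\bD$ by Step~1. In a suitable neighborhood of $\bD$, the invertible operators therefore form two connected sets
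$$
\uU_\pm=\{\pm\det\Phi>0\}.
$$
When $\dim\ker\bD=1$, every non-invertible operator in this neighborhood lies in the closure of both.

\textsl{Step 3: Following the wall.}
Let $\oO$ be a component of the set of invertible operators. Non-invertible operators exist because $\deg N\ge0$. Join a point of $\oO$ to the image of $\wW_1^\circ$ by a path that avoids the image of $\wW_2$. The first non-invertible point of this path lies in $\overline{\oO}$, so the set
$$
\{(\bD,w)\in\wW_1^\circ\mid\bD\in\overline{\oO}\}
$$
is nonempty. It is closed in $\wW_1^\circ$, and it is open by Step~2. By Step~1, $\overline{\oO}$ contains the image of an entire component of~$\wW_1$.

\textsl{Step 4: Every component of $\wW_1$ contains a pair $(\db_1,w)$ in which $\db_1$ is a theta characteristic with $h^0=1$.}
Start from any $(\db_0+A,w)\in\wW_1$, where $\db_0$ is smooth and complex linear. The $(0,1)$-form $a=(Aw)/w$ is of class $L^p$, and all operators on the segment from $\db_0+A$ to $\db_0+a$ annihilate~$w$. Write $a=a_0+\db f$ with $a_0$ smooth and $f\in W^{1,p}$. After normalizing the sections, the path
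$$
(\db_0+a-t\,\db f,\ e^{tf}w),\qquad 0\le t\le1,
$$
leads in $\wW_1$ to a smooth holomorphic structure with a holomorphic section. Join the divisor of this section, through effective divisors of degree $g-1$, to the divisor of a theta characteristic with $h^0=1$. The associated line bundles form a smooth family over an interval and can be identified with~$N$. With their canonical sections, they give the required path in~$\wW_1$.

\textsl{Step 5: Conclusion.}
We now have $\db_1\in\overline{\oO}$, so $\oO$ contains one of the two sets $\uU_\pm$ associated to~$\db_1$. The kernel and cokernel of $\db_1$ are complex lines. We define $\Phi$ using complex splittings, and $\det\Phi$ using the complex orientations.

Let $B$ be positive for~$\db_1$. If $w\ne0$ is holomorphic, then $\int_\Sigma\beta(w,Bw)\ne0$ by positivity, whereas $\int_\Sigma\beta(w,\db_1w')=0$ for every~$w'$. Thus $B$ induces an antilinear isomorphism $\ker\db_1\to\coker\db_1$, which has negative determinant. Hence $\db_1+\tau B\in\uU_-$ for small $\tau>0$. This settles the case $\uU_-\subset\oO$.

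For the other case, let $\db_2$ be a theta characteristic on $N$ with $h^0=0$. The operators $\db_1+\zeta(\db_2-\db_1)$ depend holomorphically on $\zeta\in\CC$, and the one at $\zeta=1$ is invertible. They are therefore invertible outside a discrete set. For small $\zeta\ne0$ they belong to~$\uU_+$, since $\Phi$ takes complex-linear values on them. If $\uU_+\subset\oO$, it follows that $\db_2\in\oO$, and so $\oO$ also contains $\db_2+B$ for every sufficiently small $B$ that is positive for~$\db_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Theorem~\ref{thm:components} gives a path of invertible operators $\bD_t$ from $\bD$ to some $\db+B$ with $B$ positive. Invertibility is open in~$\aA$, so we can take the path to be a smooth family of smooth operators. Choose $\rho_\delta:\Sigma\to[0,1]$ vanishing near $Z$ and equal to $1$ outside~$U_\delta$, and set $A_t=\rho_\delta(\bD_t-\bD)$. As $\delta\to0$, we have $\bD+A_t\to\bD_t$ in $\aA$ uniformly in~$t$, so these operators are invertible for small~$\delta$. The zeroth-order term $\bD+A_1-\db$ is bounded independently of $\delta$ and equals $B$ outside~$U_\delta$. Lemmas~\ref{lemma:LP} and~\ref{lemma:hyperbolic} complete the proof.
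\end{proof}

\section{Kernels on double covers}
\label{sec:double}

It remains to prove Proposition~\ref{prop:nonrigid}. We look for a two-valued solution $\pm w$ by solving an equation for $q=w^2$, which leaves the branch points free to move. This is the rank one form of the description of double covers by sections of $N/\{\pm1\}$ used by Doan and Walpuski \cite{DW:chambered}.

\begin{proof}[Proof of Proposition~\ref{prop:nonrigid}(a)]
Give $N$ the holomorphic structure~$\bD_0$. The bundle $K_\Sigma\otimes N^{-2}$ has degree zero and is nontrivial, so $H^1(N^2)=0$ and $h^0(N^2)=g-1\ge1$. Fix a holomorphic section $q_0\ne0$ of~$N^2$, and a bounded right inverse $G$ of
$$
\db:W^{1,p}(N^2)\to L^p(\Lambda^{0,1}T^*\Sigma\otimes N^2).
$$

Let $\nabla$ be a connection with $\nabla^{0,1}=\bD_0$. Any operator on $N\to(\Sigma,j')$ can be written in a local frame as
$$
\bD'w=\nabla^{0,1}_{j'}w+aw+b\bar w,
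$$
where $a$ and $b$ are $(0,1)$-forms for~$j'$. For $q=w^2$, the equation $2w\cdot\bD'w=0$ reads
\begin{equation}
\label{eqn:q}
\nabla^{0,1}_{j'}q+2aq+2b|q|=0.
\end{equation}
This is independent of the frame, so it is a global equation for sections $q$ of~$N^2$.

For $j'$ close to $j$, projecting to the $(0,1)$-forms for $j$ turns \eqref{eqn:q} into an equivalent equation $\db q+\mathcal N(q)=0$. Here $\mathcal N(0)=0$, and $\mathcal N:W^{1,p}\to L^p$ is globally Lipschitz with constant at most
$$
C\big(\|j'-j\|_{C^0}+\|a\|_{L^p}+\|b\|_{L^p}\big).
$$
When this is small, $q\mapsto q_0-G\mathcal N(q)$ is a contraction. Its fixed point $q$ solves \eqref{eqn:q}, and it is nonzero because $q_0\ne0$.

We may regard \eqref{eqn:q} as a linear equation for $q$ with bounded coefficients. By the similarity principle, $q$ has finitely many zeros, and near each of them $q=e^fz^m$ with $m\ge1$ and $f\in W^{1,p}$. Let $\varphi:\widetilde\Sigma\to(\Sigma,j')$ be the Riemann surface of~$\sqrt q$. It is branched at the zeros of odd order, and if it is disconnected we keep one component. The tautological section $w=\sqrt q$ of $\varphi^*N$ is of class $W^{1,p}$ by the local form of~$q$, and it satisfies $(\varphi^*\bD')w=0$ away from its zeros. It is therefore a nontrivial element of $\ker\varphi^*\bD'$. The smallness condition is open in $(j',\bD')$, which proves~(a).
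\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonrigid}(b)]
Since $2g-2\ge g$, every line bundle of degree $2g-2$ is effective. A generic effective divisor of this degree is therefore reduced, not canonical, and not linearly equivalent to twice an effective divisor. Let $\bD_0$ define a square root of its line bundle. Then
$$
H^0(N)=H^1(N)=H^1(N^2)=0,
$$
and $N^2$ has a holomorphic section $q_0$ with simple zeros.

The curve $C_0=\{w^2=q_0\}$ in the total space of $N$ is smooth and connected, and the bundle projection $\pi$ restricts to a branched double cover $\varphi:C_0\to\Sigma$. The normal bundle of $C_0$ is $\varphi^*N^2$. Since $\varphi_*\oO_{C_0}=\oO_\Sigma\oplus N^{-1}$, we have
$$
H^1(C_0,\varphi^*N^2)=H^1(N^2)\oplus H^1(N)=0,
$$
so $C_0$ is Fredholm regular.

Suppose $\bD_u^N=\bD_0$, and let $\psi$ be as in \S\ref{sec:nonlinear}. For $J'$ close to $J$ in $C^\infty$, the nearby $J'$-holomorphic curve $u'$ is the image of the graph of a $C^\infty$-small section~$\sigma$. Define $\psi_t(z,w)=\psi(z,\sigma(z)+tw)$. If $P,Q,R,S$ now denote the blocks of $\psi_1^*J'$, then $R(z,0)=0$ and
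$$
\psi_t^*J'=\begin{pmatrix}P(z,tw)&tQ(z,tw)\\t^{-1}R(z,tw)&S(z,tw)\end{pmatrix}.
$$
This family extends smoothly to $t=0$, where it makes $\pi$ holomorphic with respect to the complex structure on $\Sigma$ induced by~$u'$. For $J'=J$ and $t=0$, it is by \eqref{eqn:normal} the complex structure of the holomorphic line bundle $(N,\bD_0)$.

The implicit function theorem at $C_0$ thus gives, for all $J'$ near $J$ and all small $t\ge0$, an embedded curve $C'_t$ near $C_0$ that is holomorphic for this family and depends continuously on~$t$. For small $t>0$, the $J'$-holomorphic curve $\psi_t|_{C'_t}$ is simple, because $\psi$ is injective away from the self-intersections of~$u$. As $t\to0$, it converges to the branched double cover $u'\circ\pi|_{C'_0}$.
\end{proof}

\begin{remark}
Together with Lemma~\ref{lemma:LP}, part~(a) shows that for $g\ge2$, a complex-linear operator on $N$ is a limit of super-rigid operators if and only if it is a theta characteristic. The curves of Lee and Parker are in this sense the only integrable models of genus at least two that small perturbations can make super-rigid.

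Part~(a) also shows that the operators with a kernel on some double cover form a set with nonempty interior. This is in contrast with the six-dimensional setting of \cite{DW:chambered}, where they form a wall of codimension one. The introduction of that paper states the wall theorem with no restriction on the rank, but line bundles over surfaces of genus at least two must be excluded from it.
\end{remark}

\end{document}
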